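\documentclass[10pt]{amsart}

\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Cset{\mathbb{C}}
\def\Hset{\mathbb{H}}
\def\Nset{\mathbb{N}}
\def\Qset{\mathbb{Q}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsp}{\mathfrak{sp}}
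\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bq}{\mathbf q}
\newcommand{\bn}{\mathbf n}
\newcommand{\Teich}{Teichm\"uller }

\begin{document}

\title[Square-tiled surfaces with a single zero]{The Lyapunov spectrum and the monodromy of square-tiled surfaces with a single zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every \Teich curve in $\cH(4)$, and in particular every square-tiled surface, has simple Lyapunov spectrum. In the hyperelliptic component we prove that the Kontsevich-Zorich monodromy is Zariski dense, with exactly three exceptions. This comes from a rigidity theorem valid in every genus $g\geq 3$: if the second Lyapunov exponent of a \Teich curve in $\cH^{\hyp}(2g-2)$ is carried by an invariant plane, then the curve is generated by a double regular $(2g+1)$-gon, a regular $4g$-gon or a staircase. We also give a criterion for Zariski density and simplicity in $\cH^{\hyp}(2g-2)$ which involves only the moduli of the cylinders in one direction.
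\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The KZ cocycle}

A translation surface $(M,\omega)$ of genus $g$ whose $\SL_2(\Rset)$-orbit is closed is called a Veech surface, and it generates a \Teich curve. Square-tiled surfaces, or origamis, are the basic examples. Over such an orbit the Kontsevich-Zorich (KZ) cocycle has nonnegative Lyapunov exponents
$$1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq 0,$$
the strict inequality being due to G. Forni \cite{Fo1}. The spectrum is \emph{simple} if $\lambda_2>\dots>\lambda_g>0$. For the Masur-Veech measures, simplicity is a theorem of A. Avila and M. Viana \cite{AV}. For origamis it can fail already in genus $3$ \cite{Fo2}.

C. Matheus, M. M\"oller and J.-C. Yoccoz \cite{MMY} proved that an origami without automorphisms has simple spectrum if its affine group contains two suitable elements. The first must be \emph{Galois-pinching}: on the non-tautological part of homology, its characteristic polynomial is irreducible, with real roots and Galois group of order $2^{g-1}(g-1)!$. The second must act as a nontrivial unipotent $B$ such that the image of $B-\mathrm{id}$ is not Lagrangian. Assuming a conjecture of V. Delecroix and S. Leli\`evre, they deduced that all but finitely many reduced origamis in $\cH(4)$ have simple spectrum.

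C. Bonatti, A. Eskin and A. Wilkinson \cite{BEW} later obtained this conclusion unconditionally, for all but finitely many \Teich curves. Their argument gives no control on the exceptions. F. Yu \cite{Yu} observed that there are no exceptions in the hyperelliptic component $\cH^{\hyp}(4)$, as a consequence of an inequality which he conjectured and which was proved by A. Eskin, M. Kontsevich, M. M\"oller and A. Zorich \cite{EKMZ}.

The hypotheses of \cite{MMY} imply more than simplicity. Let $V$ be the symplectic orthogonal of the plane spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$ in $H^1(M,\Cset)$. We say that $(M,\omega)$ has \emph{full monodromy} if the image of its affine group is Zariski dense in $\Sp(V)$. By work of G. Prasad and A. Rapinchuk \cite{PR}, the hypotheses of \cite{MMY} force full monodromy (see \cite[\S2]{B+}). Full monodromy in turn implies simplicity, by a theorem of A. Eskin and C. Matheus \cite{EM}.

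\subsection{Main results}

The \emph{staircase} of genus $g$ is the origami with $2g-1$ squares given by the permutations
$$(1\,2)(3\,4)\cdots(2g-3\;\;2g-2)\quad\text{and}\quad(2\,3)(4\,5)\cdots(2g-2\;\;2g-1).$$
It lies in $\cH^{\hyp}(2g-2)$, as do the double regular $(2g+1)$-gon and the regular $4g$-gon of W. Veech \cite{Ve}.

\begin{theorem}\label{t.H4}
Every \Teich curve in $\cH(4)$ has simple Lyapunov spectrum. More precisely:
\begin{itemize}
\item[i)] One has $\lambda_3>0$. Moreover $\lambda_2-\lambda_3\geq\frac25$ in $\cH^{\hyp}(4)$ and $\lambda_2-\lambda_3\geq\frac15$ in $\cH^{\odd}(4)$, and both bounds are attained.
\item[ii)] In $\cH^{\hyp}(4)$ the monodromy is full, except for the three curves generated by the double regular heptagon, the regular dodecagon and the staircase with five squares.
\end{itemize}
\end{theorem}

So exactly one $\SL_2(\Zset)$-orbit of reduced origamis in $\cH^{\hyp}(4)$ fails to have full monodromy. The argument for part i) also decides in which components in genus $3$ simplicity holds without exception.

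\begin{theorem}\label{t.low}
Every \Teich curve in $\cH(3,1)$, $\cH^{\hyp}(2,2)$, $\cH(2,1,1)$ or $\cH^{\hyp}(6)$ has simple Lyapunov spectrum. The two remaining components in genus $3$, namely $\cH^{\odd}(2,2)$ and $\cH(1,1,1,1)$, contain origamis with non-simple spectrum, and so does $\cH(6)$.
\end{theorem}

Part ii) of Theorem \ref{t.H4} comes from the following rigidity statement, which is the central result of this paper. Here ``invariant'' means invariant under a finite index subgroup of the affine group.

\begin{theorem}\label{t.rigid}
Let $g\geq3$. For a \Teich curve in $\cH^{\hyp}(2g-2)$, the following are equivalent:
\begin{itemize}
\item[i)] $V$ contains a real invariant plane with Lyapunov exponents $\pm\lambda_2$;
\item[ii)] $V$ is a direct sum of real invariant planes;
\item[iii)] the curve is generated by the double regular $(2g+1)$-gon, the regular $4g$-gon or the staircase.
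\end{itemize}
In this case $\lambda_k=(2g+1-2k)/(2g-1)$ for $1\leq k\leq g$.
\end{theorem}

It follows that in these components the unipotent element in the criterion of \cite{MMY} is superfluous.

\begin{corollary}\label{c.galois}
Let $g\geq3$. An origami in $\cH^{\hyp}(2g-2)$ with a Galois-pinching affine homeomorphism has simple Lyapunov spectrum. Its monodromy is full unless it generates the same \Teich curve as the staircase.
\end{corollary}

Theorem \ref{t.rigid} also applies to non-arithmetic curves. Recall that a \Teich curve is \emph{algebraically primitive} if its trace field has degree $g$.

\begin{corollary}\label{c.prim}
For $g\geq3$, the algebraically primitive \Teich curves in $\cH^{\hyp}(2g-2)$ are generated by the double regular $(2g+1)$-gon when $2g+1$ is prime, and by the regular $4g$-gon when $g$ is a power of $2$. The only non-arithmetic \Teich curves in $\cH^{\hyp}(4)$ are those of the double heptagon and the dodecagon.
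\end{corollary}

For $g\geq5$, the first assertion is a recent theorem of M. Lee \cite{Le}, proved by an analysis of the cusps. The cases $g=3,4$ are not covered there. In genus $3$, finiteness was known from \cite{BHM} and \cite{NW}.

Our last result is a criterion which needs no Galois theory and no computation in the affine group. Consider a periodic direction whose cylinders have moduli $m_1,\dots,m_c$ (height over circumference), listed in any order. We say that a real number is \emph{uniquely represented} if it equals $n_1m_1+\dots+n_cm_c$ for exactly one $c$-tuple of nonnegative integers.

\begin{theorem}\label{t.crit}
Let $g\geq3$ and let $(M,\omega)\in\cH^{\hyp}(2g-2)$ be a Veech surface. Assume that some periodic direction has $c\geq2$ cylinders and that
\begin{itemize}
\item[i)] $(g-2)m_1$ is uniquely represented;
\item[ii)] either $c=2$, or $m_2$ is uniquely represented.
\end{itemize}
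Then $(M,\omega)$ has full monodromy and simple Lyapunov spectrum.
\end{theorem}

\begin{corollary}\label{c.two}
Let $g\geq3$. An origami in $\cH^{\hyp}(2g-2)$ has full monodromy and simple spectrum if it has a two-cylinder direction whose ratio of moduli, in lowest terms, has numerator or denominator at least $g-1$. Reduced origamis with this property exist for every possible number of squares, that is, for every $N\geq 2g-1$.
\end{corollary}

\subsection{Questions and comments}

\begin{remark}
Theorem \ref{t.H4} i) and the first sentence of Theorem \ref{t.low} are short deductions from the literature. They follow Yu's argument for $\cH^{\hyp}(4)$, and we claim no new method for them. The new arguments are those for Theorems \ref{t.rigid} and \ref{t.crit}. Both start from the Harder-Narasimhan filtration computed by F. Yu and K. Zuo \cite{YZ}. The idea of using this filtration to locate the zeros of eigenforms is due to M. Bainbridge, P. Habegger and M. M\"oller \cite{BHM}, and it is also used in \cite{Le}.
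\end{remark}

\begin{remark}
Theorem \ref{t.rigid} is false for $g=2$, where $V$ is itself a plane. The hypothesis $g\geq 3$ enters through the inequality $2g+1>6$ in the proof of Proposition \ref{p.sep}.
\end{remark}

Two natural statements are \emph{not} proved here. In $\cH^{\odd}(4)$ we show that either the monodromy is full or $V$ splits into planes with exponents $\frac25$ and $\frac15$ (Proposition \ref{p.dich}), but we do not list the curves for which it splits. In higher genus, our results fall short of answering the following question.

\begin{question}
Let $g\geq4$. Does every primitive origami in $\cH^{\hyp}(2g-2)$ outside the orbit of the staircase have full monodromy? For $g\geq5$, does it at least have simple spectrum?
\end{question}

\subsection{Outline of the paper}

Section \ref{s.background} states the results that we quote. In Section \ref{s.slopes} we study the invariant subspaces of $V$ when the Harder-Narasimhan slopes are distinct, and we prove Theorem \ref{t.H4} i) and Theorem \ref{t.low}.

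Section \ref{s.wave} proves Theorem \ref{t.rigid}. Write the family of curves as $y^2=P(x,t)$. An invariant plane as in i) forces $1/y$ to satisfy a linear wave equation in $(x,t)$. This equation has enough conserved quantities to separate the variables. The motion of the branch points can then be integrated, and only Chebyshev polynomials survive.

Section \ref{s.cusp} proves Theorem \ref{t.crit}. At a cusp, the Fourier coefficients of the derivative of the period map lie in the Lie algebra of the monodromy. The hypothesis on the moduli isolates enough of these coefficients to show that this Lie algebra is all of $\fsp(V)$.

\section{Background and notations}\label{s.background}

\subsection{The monodromy of a Veech surface}

Throughout, $(M,\omega)$ is a Veech surface of genus $g\geq3$. We write $H=H^1(M,\Cset)=H^{st}\oplus V$, where $H^{st}$ is the tautological plane, and we denote the intersection form by $\langle\cdot,\cdot\rangle$. For $t$ in the upper half-plane $\Hset$, let $M_t$ be the complex structure on $M$ for which
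$$\omega_t=\mathrm{Re}\,\omega+t\,\mathrm{Im}\,\omega$$
is holomorphic. Let $E_t\subset H$ be the space of classes of holomorphic forms on $M_t$.

Fix a normal subgroup $\Gamma$ of finite index in the affine group. We choose it to act freely on $\Hset$, with unipotent monodromy at the cusps, and with connected Zariski closure $G\subset \Sp(H)$. Let $\fg$ be the complex Lie algebra of $G$, and let $\fg_V$ be its image in $\fsp(V)$. Being invariant then means being $\Gamma$-invariant, or equivalently $\fg$-invariant. The monodromy is full when $\fg_V=\fsp(V)$.

\begin{theorem}[Deligne \cite{De}, Schmid \cite{Sc}]\label{t.hodge}
The Lie algebra $\fg$ is semisimple. The Hodge components of an invariant tensor are invariant and do not depend on $t$.
\end{theorem}

We recall two standard consequences (see also \cite{An}). Both use that $G$ is the common stabilizer of the invariant tensors.

First, the operator $J_t$, equal to $1$ on $E_t$ and to $-1$ on $\overline{E_t}$, normalizes $\fg$. Hence the stabilizer of $E_t$ in $\fg$ has the complement
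$$\fn_t=\{X\in\fg:\ X(H)\subset\overline{E_t}\subset\ker X\},$$
whose dimension is independent of $t$.

Second, the Higgs field annihilates flat tensors of pure type. Hence the derivative of $t\mapsto E_t$, which is a linear map $E_t\to H/E_t$, is induced by an element of $\fg$.

\subsection{Slopes and exponents}

The spaces $E_t$ form a vector bundle on $\Hset/\Gamma$. It extends to a bundle $\cE$ on the compactified curve, whose fiber at a cusp is the space of stable forms. We have $\cE=\mathcal L\oplus\cE_V$, where $\mathcal L$ is the line bundle generated by $\omega_t$. We normalize degrees by $\deg\mathcal L=1$. The slopes of the Harder-Narasimhan filtration of $\cE$, repeated according to rank, are denoted by $1=w_1\geq w_2\geq\dots\geq w_g$.

\begin{theorem}[Yu-Zuo \cite{YZ}]\label{t.YZ}
In $\cH^{\hyp}(2g-2)$ the Harder-Narasimhan filtration is
$$\mathcal L=\cF_0\subset\cF_1\subset\dots\subset\cF_{g-1}=\cE,$$
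where $\cF_k$ consists of the forms vanishing to order at least $2(g-1-k)$ at the zero of $\omega$. Its slopes are $w_k=(2g+1-2k)/(2g-1)$. In genus $3$ the slopes are as follows.
$$\begin{array}{c|ccccc}
 &\cH^{\hyp}(4)&\cH^{\odd}(4)&\cH(3,1)&\cH^{\hyp}(2,2)&\cH(2,1,1)\\ \hline
w_2&3/5&2/5&1/2&2/3&1/2\\
w_3&1/5&1/5&1/4&1/3&1/3
\end{array}$$
\end{theorem}

\begin{theorem}[Eskin-Kontsevich-M\"oller-Zorich \cite{EKMZ}]\label{t.EKMZ}
For every \Teich curve and every $k$, one has $\lambda_1+\dots+\lambda_k\geq w_1+\dots+w_k$, with equality for $k=g$.
\end{theorem}

We also use the Kontsevich-Forni formula for a subsystem \cite{BM}: if a real invariant plane $B$ is compatible with the Hodge decomposition, then its exponents are $\pm\deg(\cE\cap B)$.

\begin{theorem}[Eskin-Matheus \cite{EM}]\label{t.EM}
Assume that $(M,\omega)$ has no nontrivial automorphism. Let $B\subset V$ be a real symplectic isotypic component for the affine group, and assume that the image of this group is Zariski dense in $\Sp(B)$. Then the exponents of $B$ are distinct, and in particular nonzero.
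\end{theorem}

A surface with a single zero has no nontrivial automorphism \cite[\S2.3]{MMY}.

\section{Distinct slopes and simplicity in low genus}\label{s.slopes}

\subsection{Invariant subspaces}

\begin{lemma}\label{l.blocks}
Assume that $w_2>\dots>w_g>0$.
\begin{itemize}
\item[i)] No nonzero invariant subspace of $V$ is contained in all the $E_t$, or in all the $\overline{E_t}$.
\item[ii)] An endomorphism $T$ of $V$ which commutes with $\Gamma$ preserves $V\cap E_t$ and $V\cap\overline{E_t}$. It preserves the Harder-Narasimhan filtration of $\cE_V$, and it is zero if it vanishes on $\cE_V$.
\item[iii)] The space $V$ is a direct sum of pairwise non-isomorphic irreducible invariant subspaces, called \emph{blocks}, which are compatible with the Hodge decomposition. As $B$ runs over the blocks, the slopes of the bundles $\cE\cap B$ partition $\{w_2,\dots,w_g\}$ into nonempty subsets. Moreover $\deg(\cE\cap B)=\deg(\cE\cap\overline B)$.
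\end{itemize}
\end{lemma}

\begin{proof}
An invariant subspace contained in all the $E_t$ has an invariant complement, so it defines a direct summand of $\cE_V$. This summand is flat with unipotent monodromy at the cusps, so it has degree $0$. Since $w_g>0$, it is zero. Together with complex conjugation, this proves i).

By Theorem \ref{t.hodge}, the components of $T$ of types $(1,-1)$ and $(-1,1)$ commute with $\Gamma$. Their images are invariant, and lie in $E_t$ and $\overline{E_t}$ respectively. By i) these components vanish, so $T$ has type $(0,0)$. It therefore induces an endomorphism of $\cE_V$, and any such endomorphism preserves the Harder-Narasimhan filtration. If $T$ vanishes on $\cE_V$, then its image lies in $\overline{E_t}$, and $T=0$ by i). This proves ii).

The commutant of $\Gamma$ in $\mathrm{End}(V)$ is a semisimple algebra. By ii) it embeds in an algebra of triangular matrices, so it is commutative. Thus $V$ is multiplicity free. By ii) again, the projections onto the blocks are compatible with the Hodge decomposition. So $\cE_V$ is the direct sum of the bundles $\cE\cap B$, which are nonzero by i). This gives the partition of the slopes. Finally, the intersection form identifies $B/(\cE\cap B)$ with the dual of $\cE\cap\overline B$, and the flat bundle $B$ has degree $0$.
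\end{proof}

\begin{lemma}\label{l.small}
Under the same assumption, let $B=\overline B$ be a block of dimension at most $6$. Then either $\fg$ acts on $B$ as $\fsp(B)$, or $\dim B=6$ and the three nonnegative exponents of $B$ coincide.
\end{lemma}

\begin{proof}
The image $\fg_B$ of $\fg$ is an irreducible semisimple subalgebra of $\fsp(B)$. If it is proper, then it is either $\fsl_2$ acting by $\mathrm{Sym}^3$ or $\mathrm{Sym}^5$, or $\fsl_2\oplus\mathfrak{so}_3$ acting on $\Cset^2\otimes\Cset^3$. The operator $J_t|_B$ is traceless and normalizes $\fg_B$, so it belongs to $\fg_B$ by Schur's lemma. It has exactly two eigenvalues, which excludes the symmetric powers.

In the last case, the same fact shows that $J_t$ has no component in $\mathfrak{so}_3$. This factor is then of type $(0,0)$, so its real form preserves the Hodge norm and is compact. The cocycle takes values in $\SL_2(\Rset)\times\mathrm{SO}(3)$, and its exponents have multiplicity three.
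\end{proof}

\begin{proposition}\label{p.dich}
Let $g=3$ and assume that $w_2>w_3>0$. Then either the monodromy is full, or $V$ is the sum of two real invariant planes with exponents $\pm w_2$ and $\pm w_3$.
\end{proposition}

\begin{proof}
If there is one block, Lemma \ref{l.small} applies. Otherwise there are two blocks, each carrying one slope. They are real because $w_2\neq w_3$, so they are planes.
\end{proof}

\subsection{Proof of Theorem \ref{t.H4} i) and of Theorem \ref{t.low}}

In the five components of genus $3$ listed in Theorem \ref{t.YZ}, Theorem \ref{t.EKMZ} gives
$$\lambda_2\geq w_2>w_3\geq\lambda_3 .$$
By \cite{ABN}, the only orbit closure in genus $3$ with a zero exponent is that of the Eierlegende Wollmilchsau, which lies in $\cH(1,1,1,1)$. So $\lambda_3>0$. (In $\cH(4)$ this also follows from Proposition \ref{p.dich} and Theorem \ref{t.EM}.) The bound $\lambda_2-\lambda_3\geq w_2-w_3$ is an equality whenever $V$ splits. This happens for the staircase (see Subsection \ref{ss.end}) and for the Prym origamis in $\cH^{\odd}(4)$ \cite[\S6.6]{MMY}.

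In $\cH^{\hyp}(6)$ we have
$$\lambda_2\geq\tfrac57,\qquad\lambda_2+\lambda_3\geq\tfrac87,\qquad\lambda_2+\lambda_3+\lambda_4=\tfrac97.$$
Since $\lambda_2<1$, it follows that $\lambda_2>\frac47\geq\lambda_3>\frac17\geq\lambda_4$. It remains to see that $\lambda_4>0$. Two disjoint nonempty subsets of $\{\frac57,\frac37,\frac17\}$ never have the same sum. By Lemma \ref{l.blocks} iii), each block is therefore real, and it is preserved by the whole affine group, since different blocks have different degrees. As $\lambda_2>\lambda_3$, Lemma \ref{l.small} shows that $\fg$ acts on each block as the full symplectic algebra. Theorem \ref{t.EM} gives $\lambda_4>0$.

We turn to the counterexamples. In $\cH(1,1,1,1)$ there is the Eierlegende Wollmilchsau \cite{Fo2}. For the other two, note that if a real endomorphism of $V$ commutes with $\Gamma$ and has no real eigenvalue, then every exponent of $V$ has even multiplicity.

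Take a cyclic triple cover of $\Rset^2/(2\Zset\times\Zset)$ ramified over the two integer points. It is an origami in $\cH(2,2)$, and a generator of the deck group acts on $V$ with eigenvalues $e^{\pm2\pi i/3}$. So its spectrum is not simple, and by the above it lies in $\cH^{\odd}(2,2)$.

Finally, take the origami with squares indexed by $\Zset/7$ and with permutations $k\mapsto k+1$ and $k\mapsto2k$. Their commutator is a $7$-cycle, so the origami lies in $\cH(6)$. The sum of the shifts by $1$, $2$ and $4$ is an operator on $\Rset^{\Zset/7}$ which commutes with both permutations. It therefore acts on the cohomology of the origami, commuting with a finite index subgroup of the affine group. Its eigenvalues on $V$ are $(-1\pm\sqrt{-7})/2$. \hfill$\Box$

\section{A wave equation attached to the second exponent}\label{s.wave}

Until Subsection \ref{ss.end} we assume that $(M,\omega)\in\cH^{\hyp}(2g-2)$, with $g\geq3$, and that $B\subset V$ is a real invariant plane with exponents $\pm\lambda_2$. Dots denote derivatives with respect to $t$.

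\subsection{The equation}

By Lemma \ref{l.blocks}, the plane $B$ is a block and $\lambda_2=\deg(\cE\cap B)$ is one of the slopes $w_2,\dots,w_g$. Since $\lambda_2\geq w_2$, it equals $w_2$. A line subbundle of this degree is contained in $\cF_1$. So a local generator $e_t$ of $\cE\cap B$ has the form $e_t=x\,\omega_t$, where $x$ is a function of degree two on $M_t$ with a double pole at the zero of $\omega_t$.

By Lemma \ref{l.blocks} i), the function $\langle\dot e_t,e_t\rangle$ is not identically zero. We restrict $t$ to a small disc and rescale $e_t$ so that this function is constant. Then, in cohomology,
\begin{equation}\label{e.PF}
\ddot\omega_t=0,\qquad\ddot e_t=S(t)\,e_t
\end{equation}
for some holomorphic function $S$. Put $y=dx/\omega_t$. The curve $M_t$ is given by
$$y^2=P(x,t)=a(t)\prod_{i=1}^{2g+1}\bigl(x-x_i(t)\bigr),$$
with distinct roots $x_i$, and $\omega_t=\Phi\,dx$ with $\Phi=1/y=P^{-1/2}$. The derivatives of cohomology classes are represented by differentiating at fixed $x$. This produces meromorphic forms without residues.

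\begin{proposition}\label{p.wave}
There is a polynomial $r(x,t)$, of degree at most $2$ in $x$, such that
\begin{equation}\label{e.wave}
\Phi_{tt}=(r\Phi)_{xx}-S\,(x\Phi)_x .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e.PF} there are meromorphic functions $f_0$, $f_1$ on $M_t$, odd under the hyperelliptic involution, such that
$$\Phi_{tt}=\partial_xf_0,\qquad x\Phi_{tt}-Sx\Phi=\partial_xf_1 .$$
They have poles only over the $x_i$, where they are $O((x-x_i)^{-3/2})$. At infinity, odd functions expand in half-integer powers of $x$, so $f_0=O(x^{1/2-g})$ and $f_1=O(x^{3/2-g})$. The odd function $h=xf_0-f_1$ satisfies
$$\partial_xh=f_0+Sx\Phi .$$
Hence $h=O((x-x_i)^{-1/2})$ at each $x_i$, and $r=h/\Phi$ is a polynomial in $x$. At infinity $h=O(x^{3/2-g})$, while $\Phi$ has exact order $x^{-1/2-g}$, so $\deg r\leq2$. Finally $f_0=(r\Phi)_x-Sx\Phi$, and we differentiate in $x$.
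\end{proof}

\begin{lemma}\label{l.roots}
Each root $x_i$ satisfies
\begin{gather}
\dot x_i^2=r(x_i),\label{e.char}\\
\dot x_i\,\frac{d}{dt}\log P_x(x_i)=\ddot x_i+\tfrac12r_x(x_i)-Sx_i.\label{e.transport}
\end{gather}
\end{lemma}

\begin{proof}
Write $\Phi=s^{-1/2}\varphi(x,t)$ with $s=x-x_i(t)$, so that $\varphi(x_i,t)=P_x(x_i)^{-1/2}$. The two sides of \eqref{e.wave} are
\begin{gather*}
\tfrac34\dot x_i^2\varphi\,s^{-5/2}+\bigl(\tfrac12\ddot x_i\varphi+\dot x_i\varphi_t\bigr)s^{-3/2}+O(s^{-1/2}),\\
\tfrac34r\varphi\,s^{-5/2}+\bigl(\tfrac12Sx\varphi-(r\varphi)_x\bigr)s^{-3/2}+O(s^{-1/2}).
\end{gather*}
Expand the coefficients in powers of $s$. The terms in $s^{-5/2}$ give \eqref{e.char}. Using \eqref{e.char}, the terms in $s^{-3/2}$ give
$$\dot x_i(\varphi_t+\dot x_i\varphi_x)=-\tfrac12\varphi\,\bigl(\ddot x_i+\tfrac12r_x-Sx_i\bigr)\quad\text{at }x=x_i.$$
This is \eqref{e.transport}.
\end{proof}

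\subsection{Conserved quantities}

For a polynomial $F\in\Cset[x]$, put
$$\theta_t(F)=\sum_{i=1}^{2g+1}\frac{\dot x_i\,F(x_i)}{P_x(x_i)},\qquad\cD_tF=rF''+SxF' .$$
The operator $\cD_t$ does not raise degrees.

\begin{lemma}\label{l.conserved}
If $\deg F\leq2g-2$, then $\theta(F):=\theta_t(F)$ does not depend on $t$, and $\theta(\cD_tF)=0$. Moreover $\theta(1)\neq0$.
\end{lemma}

\begin{proof}
Let $c_F(t)\in H$ be the class of the form $F\Phi\,dx$, which has no residues. Integrating by parts in \eqref{e.wave} gives
$$\ddot c_F=c_{\cD_tF}.$$
The class $\eta=\dot\omega_t=\mathrm{Im}\,\omega$ is constant, and it is represented by $\Phi_t\,dx$. Recall that, up to a universal nonzero factor, $\langle\alpha,\beta\rangle$ is the sum of the residues of $(\int\alpha)\beta$.

Take $\beta=F\Phi\,dx$, and $\alpha=\Phi\,dx$ or $\alpha=\Phi_t\,dx$. At infinity $(\int\alpha)\beta=O(x^{-2})\,dx$, because $\deg F\leq2g-2$, so there is no residue there. For $\alpha=\Phi\,dx$ there is no other pole. For $\alpha=\Phi_t\,dx$, the primitive near $x_i$ begins with $-\dot x_i\varphi\,s^{-1/2}$, which gives the residue $-2\dot x_iF(x_i)/P_x(x_i)$ on $M_t$. Therefore
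$$\langle\omega_t,c_F\rangle=0,\qquad\langle\eta,c_F\rangle=\kappa\,\theta_t(F),$$
with a constant $\kappa\neq0$. Differentiating the first identity twice gives
$$0=2\langle\eta,\dot c_F\rangle+\langle\omega_t,c_{\cD_tF}\rangle=2\langle\eta,\dot c_F\rangle .$$
So $\theta_t(F)$ is constant. Differentiating the second identity twice then gives $\theta(\cD_tF)=0$. Finally, $\kappa\,\theta(1)=\langle\mathrm{Im}\,\omega,\mathrm{Re}\,\omega\rangle\neq0$.
\end{proof}

By Lagrange interpolation,
\begin{equation}\label{e.lagrange}
\sum_i Q(x_i)/P_x(x_i)=0\qquad\text{whenever }\deg Q\leq2g-1.
\end{equation}
Since $\theta(1)\neq0$, we conclude:
\begin{equation}\label{e.notaffine}
\text{for no $t$ is there an affine function $\ell$ with $\dot x_i=\ell(x_i)$ for all $i$.}
\end{equation}
In particular $r(\cdot,t)\neq0$, by \eqref{e.char}. We call a root \emph{fixed} if it is constant in $t$, and \emph{moving} otherwise.

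\begin{proposition}\label{p.sep}
There are a polynomial $r_0\neq0$, a constant $S_0$ and a nonvanishing function $\rho(t)$ such that $r=\rho^2r_0$ and $S=\rho^2S_0$.
\end{proposition}

\begin{proof}
Consider the pairs $(\tilde r,\tilde S)$, with $\deg\tilde r\leq2$ and $\tilde S\in\Cset$, such that $\theta(\tilde rF''+\tilde SxF')=0$ for all $F$ of degree at most $2g-2$. By Lemma \ref{l.conserved} they form a vector space which is independent of $t$ and contains every pair $(r(\cdot,t),S(t))$. It suffices to show that its dimension is at most one.

Otherwise it contains a pair $(\tilde r,0)$ with $\tilde r\neq0$. Fix a value of $t$ at which no moving root is a zero of $\tilde r$. The numbers $v_i=\dot x_i\tilde r(x_i)$ satisfy the $2g-3$ independent linear conditions
$$\sum_iv_i\,x_i^k/P_x(x_i)=0,\qquad0\leq k\leq2g-4 .$$
The space of solutions of this system has dimension $4$. By \eqref{e.lagrange} it consists of the vectors $(Q(x_i))_i$ with $\deg Q\leq3$. So $\dot x_i\tilde r(x_i)=Q(x_i)$ for such a polynomial $Q$.

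By \eqref{e.char}, the polynomial $Q^2-\tilde r^2r$ vanishes at the $2g+1\geq7$ roots. Its degree is at most $6$, so it is zero. Hence $Q=\tilde r\ell$ and $r=\ell^2$, with $\deg\ell\leq1$. For a moving root we get $\dot x_i=\ell(x_i)$. For a fixed root, \eqref{e.char} gives $\ell(x_i)=0=\dot x_i$. This contradicts \eqref{e.notaffine}.
\end{proof}

\subsection{The motion of the branch points}

Let $D_n$ be the Chebyshev polynomial, normalized by $D_n(z+z^{-1})=z^n+z^{-n}$.

\begin{proposition}\label{p.cheb}
After an affine change of $x$ with constant coefficients, the polynomial $P/a$ is one of
\begin{equation}\label{e.families}
D_{2g+1}(x)-u,\qquad(x+2)(D_{2g}(x)-u),\qquad(x^2-4)(D_{2g-1}(x)-u),
\end{equation}
where $u=u(t)$ is not constant.
\end{proposition}

\begin{proof}
Introduce the time $\tau$ with $d\tau=\rho\,dt$, and denote derivatives with respect to $\tau$ by primes. By \eqref{e.char}, we have $(x_i')^2=r_0(x_i)$. The fixed roots are therefore zeros of $r_0$, so the number $n$ of moving roots is at least $2g-1\geq5$.

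A moving root satisfies $x_i''=\frac12\partial_xr_0(x_i)$, and $\ddot x_i=\rho^2x_i''+\rho\rho'x_i'$. Substituting in \eqref{e.transport} and dividing by $\rho^2x_i'$, we obtain, for every moving root,
\begin{equation}\label{e.f}
f(\tau)=\sum_{j\neq i}\frac{x_i'-x_j'}{x_i-x_j}-\frac{L(x_i)}{x_i'} .
\end{equation}
Here $f=\rho'/\rho-a'/a$ and $L=\partial_xr_0-S_0x$. What matters is that $f$ \emph{does not depend on} $i$, and that $L$ is a polynomial with constant coefficients.

This form of \eqref{e.f} is preserved by affine changes of $x$ and rescalings of $\tau$. So we may assume that $r_0$ is $1$, $x^2$, $4x$ or $x^2-4$. In each case the roots are entire functions of $\tau$, and $f$ extends meromorphically to $\Cset$. We compare the poles of the right-hand side of \eqref{e.f} for different $i$.

\smallskip
{\bf Case 1: $r_0=1$.} The roots are $c_i+\tau$ for $i\in I_+$ and $c_i-\tau$ for $i\in I_-$. Both sets are nonempty, by \eqref{e.notaffine}. For $i\in I_+$, the poles of $f$ are the points $2\tau=c_j-c_i$ with $j\in I_-$. This finite set must be independent of $i$, so $I_+$ has one element. In the same way $I_-$ has one element. This contradicts $n\geq5$.

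\smallskip
{\bf Case 2: $r_0=x^2$.} The moving roots are $ze^{\tau}$ for $z\in Z_+$ and $ze^{-\tau}$ for $z\in Z_-$, where $Z_\pm\subset\Cset^*$ are finite. Both sets are nonempty, by \eqref{e.notaffine}. If $x_i=ze^\tau$, the poles of $f$ are given by $e^{2\tau}\in z^{-1}Z_-$. So $Z_-$ is invariant under multiplication by ratios of elements of $Z_+$, and symmetrically. It follows that $Z_+$ and $Z_-$ are cosets of the same finite group of roots of unity. Since there are $2g+1$ roots, this group has order $g$, and $0$ is a fixed root. Thus
$$P=a\,x(x^g-\alpha)(x^g-\beta)$$
for some functions $\alpha,\beta$ of $t$. Then $P_x$ is constant on each of the two cosets, while the numbers $\dot x_i=\pm\rho x_i$ add up to zero on each. So $\theta(1)=0$, a contradiction.

\smallskip
{\bf Case 3: $r_0=4x$.} The moving roots are $(\tau+c_i)^2$, with distinct $c_i$, and $0$ may be a fixed root. In \eqref{e.f}, a moving root $x_j$ contributes $1/(\tau+\frac12(c_i+c_j))$. The remaining terms add up to a function of $\tau+c_i$ which does not depend on $i$. It has at most a simple pole, located at $0$, with some residue $b$. Comparing residues, we see that the divisor
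$$\sum_{j\neq i}[c_i+c_j]+b\,[2c_i],$$
where $j$ runs over the moving roots, is independent of $i$. Its first two moments are
$$(n-2+2b)c_i+\sum_jc_j\qquad\text{and}\qquad(n-4+4b)c_i^2+2c_i\sum_jc_j+\sum_jc_j^2 .$$
Since $c_i$ takes more than two values, we get $n-2+2b=n-4+4b=0$. Hence $n=0$, a contradiction.

\smallskip
{\bf Case 4: $r_0=x^2-4$.} The moving roots are $z_ie^\tau+(z_ie^\tau)^{-1}$, with distinct $z_i\in\Cset^*$, and $\pm2$ may be fixed roots. In \eqref{e.f}, a moving root $x_j$ contributes
$$\frac{z_iz_je^{2\tau}+1}{z_iz_je^{2\tau}-1},$$
which has residue $1$ at the points where $e^{-2\tau}=z_iz_j$. The remaining terms add up to $R(z_ie^\tau)$, where $R$ is a rational function which does not depend on $i$. On $\Cset^*$ it has at most simple poles, located at $\pm1$. Let $2b$ be the sum of the residues of $R(e^\tau)$ at $0$ and at $\pi\sqrt{-1}$. The residues of $\frac12(f(\tau)+f(\tau+\pi\sqrt{-1}))$ show that the divisor
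$$\sum_{j\neq i}[z_iz_j]+b\,[z_i^2]$$
is independent of $i$. Its first moment is $(b-1)z_i^2+z_i\sum_jz_j$. Since $z_i$ takes more than two values, $b=1$.

Thus, if $Z$ denotes the set of all the $z_j$, the set $z_iZ$ is independent of $i$. This means that $Z$ is a coset of the group of $n$-th roots of unity. Consequently the product of the factors $x-x_j$ over the moving roots is $D_n(x)-u$, with $u=(z_1e^\tau)^n+(z_1e^\tau)^{-n}$. There are zero, one or two fixed roots. After replacing $x$ by $-x$ if necessary, we obtain the three families \eqref{e.families}.
\end{proof}

\subsection{Proof of Theorem \ref{t.rigid} and of its consequences}\label{ss.end}

\begin{proof}[Proof of Theorem \ref{t.rigid}]
Assume i). The \Teich curve is a closed algebraic curve in the projectivized stratum. By Proposition \ref{p.cheb} it contains an open piece of one of the families \eqref{e.families}, equipped with the form $dx/y$. So it contains the closure of that family.

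In the first two families, let $u\to\infty$ and rescale $x$. The limits are $y^2=x^{2g+1}-1$ and $y^2=x(x^{2g}-1)$, with the form $dx/y$. These are the only points of the projectivized component with a rotational symmetry of order $4g+2$ and $4g$ respectively. So they are the double regular $(2g+1)$-gon and the regular $4g$-gon.

In the third family put $n=2g-1$. The identity $n^2(D_n^2-4)=(x^2-4)(\partial_xD_n)^2$ shows that
$$(X,Y)=\bigl(D_n(x),\ y\,\partial_xD_n(x)/n\bigr)$$
defines a map of degree $n$ to the elliptic curve $Y^2=(X^2-4)(X-u)$. It pulls $dX/Y$ back to $n\,dx/y$. The map is therefore branched over one point, where it is totally ramified. So, up to $\mathrm{GL}_2^+(\Rset)$, the surface is an origami with $n$ squares whose two permutations have an $n$-cycle as commutator. Its monodromy group is contained in that of $D_n$, which is dihedral, so it is the whole dihedral group. After a Nielsen move, that is, after the action of an element of $\SL_2(\Zset)$, both permutations are reflections. Since $n$ is odd, a generating pair of reflections is unique up to relabelling, and it defines the staircase. This proves iii).

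Assume iii). For the regular polygons, ii) is known \cite{BM}, \cite{Wr}. For the staircase it is known too \cite{EKZ}, and can be seen as follows. The permutation representation of the dihedral group is the sum of the trivial representation and $g-1$ distinct real planes. Each of these planes is a local system on the punctured torus whose monodromy around the puncture has no fixed vector. So its cohomology has dimension two. These cohomology groups are real invariant planes with sum $V$.

Finally, assume ii). By Lemma \ref{l.blocks} the planes are the blocks, and their exponents are the slopes $w_2,\dots,w_g$. This gives i) and the formula for $\lambda_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.H4} ii)]
By Proposition \ref{p.dich}, the monodromy fails to be full exactly when $V$ is a sum of real invariant planes. Apply Theorem \ref{t.rigid} with $g=3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.galois}]
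Consider a subgroup of $\Sp(V)$ which contains a Galois-pinching element $A$ and an element of infinite order not commuting with $A$. By \cite[Theorem 9.10]{PR} (see \cite[\S2]{B+}), the identity component of its Zariski closure is either $\Sp(V)$ or a product of $g-1$ copies of $\SL_2$, acting on real planes spanned by eigenvectors of $A$. This applies to the image of the affine group, because $\fg_V$ is semisimple and nonzero.

In the first case the spectrum is simple by Theorem \ref{t.EM}. In the second case Theorem \ref{t.rigid} applies, and the spectrum is again simple. The two regular polygons have trace fields $\Qset(\cos\frac{2\pi}{2g+1})$ and $\Qset(\cos\frac{2\pi}{4g})$, which are different from $\Qset$. So only the curve of the staircase can contain an origami.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.prim}]
The Galois conjugates of the tautological plane are real invariant planes, and their sum is direct \cite{Mo}. For an algebraically primitive curve they span $H$, so Theorem \ref{t.rigid} applies. The trace fields above have degree $g$ exactly when $2g+1$ is prime, respectively when $g$ is a power of $2$. A non-arithmetic curve in $\cH^{\hyp}(4)$ has at least one conjugate plane inside $V$. So its monodromy is not full, and Theorem \ref{t.H4} ii) applies.
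\end{proof}

\section{Fourier coefficients at a cusp}\label{s.cusp}

In this section $(M,\omega)\in\cH^{\hyp}(2g-2)$ is a Veech surface whose horizontal direction is periodic. The horizontal cylinders $C_1,\dots,C_c$ have core curves $\gamma_j$, circumferences $\ell_j$ and moduli $m_j$. The expansion used below is a form of the classical plumbing formulas of J. Fay \cite{Fa} and A. Yamada \cite{Ya}. We derive the version that we need.

\subsection{Plumbing in flat coordinates}

Since $\omega$ has a single zero, the complement of the $\gamma_j$ is connected. The hyperelliptic involution $\iota$ preserves each $C_j$. Otherwise $\gamma_j$ would project to a simple closed curve on the sphere $M/\iota$, and $\gamma_j\cup\iota\gamma_j$ would disconnect $M$.

On $C_j$ put $\zeta_j^+=\exp(2\pi iz/\ell_j)$, where $z$ is a flat coordinate which is real on the bottom boundary, and put $\zeta_j^-=\zeta_j^+\circ\iota$. For $\bq=(q_1,\dots,q_c)$ near $0$, replace $C_j$ by the neck
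$$\{\zeta_j^+\zeta_j^-=q_j,\ |\zeta_j^\pm|<1\},$$
and keep the gluings along the boundaries. This gives a holomorphic family of stable curves $M(\bq)$, equipped with an involution $\iota$ and a stable form $\omega(\bq)$. For $\mathrm{Im}\,t$ large,
\begin{equation}\label{e.qt}
M_t=M(\bq(t)),\qquad q_j(t)=\varepsilon_j\,e^{2\pi im_jt},\qquad|\varepsilon_j|=1 .
\end{equation}

The curve $M(0)$ is irreducible, and $M(0)/\iota$ is a sphere. Choose a coordinate $x$ on this sphere which sends the zero of $\omega(0)$ to infinity. The nodes lie over distinct points $a_1,\dots,a_c$, and $x-a_j$ is a local coordinate on each branch of the $j$-th node. The stable forms on $M(0)$ are the forms $A(x)\,\omega(0)$ with $\deg A\leq g-1$. We identify them with the space $\mathcal P$ of these polynomials. The fiber of $\cF_k$ at the cusp consists of the polynomials of degree at most $k$.

Let $W\subset H$ be spanned by the Poincar\'e duals of the $\gamma_j$. Then $W^\perp/W$ is the first cohomology of the normalization of $M(0)$. Let $\Lambda\subset W^\perp$ be the preimage of the antiholomorphic classes. It is a Lagrangian subspace of $H$.

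The image of a class in $H/\Lambda$ depends only on its periods along cycles which do not cross the necks. Therefore a stable form on $M(\bq)$ has a well-defined image in $H/\Lambda$, and this map depends holomorphically on $\bq$. For $\bq=0$ it is an isomorphism $\mathcal P\simeq H/\Lambda$. Indeed, a form in its kernel has no residues, and its class on the normalization is both holomorphic and antiholomorphic. So each $\alpha\in\mathcal P$ extends uniquely to a holomorphic family of forms $\alpha(\bq)$ with constant image in $H/\Lambda$. The constant polynomial $1$ extends to $\omega(\bq)$.

The function $\alpha(\bq)/\omega(\bq)$ is $\iota$-invariant and holomorphic on the $j$-th neck. So it has an expansion
$$\frac{\alpha(\bq)}{\omega(\bq)}=b_{j,0}(\alpha)+\sum_{k\geq1}b_{j,k}(\alpha,\bq)\,\bigl((\zeta_j^+)^k+(\zeta_j^-)^k\bigr).$$
The coefficients are linear in $\alpha$ and holomorphic in $\bq$. The constant term $b_{j,0}$ is a multiple of the period along $\gamma_j$, so it does not depend on $\bq$. For $\bq=0$ and $\alpha=A\,\omega(0)$, the $b_{j,k}$ are the Taylor coefficients of $A(x)$ in the coordinate $\zeta_j^+$. In particular:
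\begin{itemize}
\item $b_{j,0}(A)=A(a_j)$;
\item $b_{j,1}(A,0)$ is a nonzero multiple of $A'(a_j)$;
\item $b_{j,1}(A,0)=\dots=b_{j,k}(A,0)=0$ if and only if $(x-a_j)^k$ divides $A'$.
\end{itemize}

The derivative in $t$ of the class of $\alpha(\bq(t))$ lies in $\Lambda$. It defines a linear map $H/\Lambda\to\Lambda$. We regard this map both as an endomorphism of $H$ and, through the intersection form, as a bilinear form on $\mathcal P$. By the Ahlfors-Rauch formula (see \cite[\S2]{Fo1}), this bilinear form is a nonzero multiple of the mean value of $(\alpha/\omega_t)(\beta/\omega_t)$ for the flat area of $M_t$. The mean value over $C_j$ is the constant Fourier coefficient, and the area of $C_j$ is proportional to $m_j\ell_j^2$. So, up to a constant factor, the map is $\Theta(\bq(t))$, where
\begin{equation}\label{e.Theta}
\Theta(\bq)=\sum_{j=1}^cm_j\ell_j^2\Bigl(b_{j,0}\otimes b_{j,0}+2\sum_{k\geq1}q_j^k\;b_{j,k}(\cdot,\bq)\otimes b_{j,k}(\cdot,\bq)\Bigr).
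\end{equation}
We write $\Theta(\bq)=\sum_{\bn\in\Nset^c}\Theta_{\bn}\bq^{\bn}$ for the Taylor series of \eqref{e.Theta}.

\subsection{The coefficients lie in the monodromy algebra}

\begin{lemma}\label{l.limit}
The subspace $\overline{E_t}$ converges to $\Lambda$ as $t\to i\infty$ along the imaginary axis.
\end{lemma}

\begin{proof}
The difference $\Theta(\bq(t))-\Theta_0$ decays exponentially. Hence the class of $\alpha(\bq(t))$ is
$$\kappa\,t\,\Theta_0\alpha+\alpha_*+o(1),$$
where $\kappa\neq0$ is a constant and $\alpha_*\in H$ depends linearly on $\alpha$. The kernel of $\Theta_0$ on $\mathcal P$ consists of the forms without residues, and its image is $W$. For $\alpha$ in this kernel, $\alpha_*$ lies in $W^\perp$ and projects to the class of $\alpha$ on the normalization. So $E_t$ converges to the preimage of the holomorphic classes, which is $\overline\Lambda$.
\end{proof}

\begin{proposition}\label{p.fourier}
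If $n_1m_1+\dots+n_cm_c$ is uniquely represented, then $\Theta_{\bn}\in\fg$.
\end{proposition}

\begin{proof}
Let $\fn\subset\fg$ be a limit of the subspaces $\fn_t$ along a sequence $t\to i\infty$. By Lemma \ref{l.limit}, its elements vanish on $\Lambda$ and take values in $\Lambda$. For $\mathrm{Im}\,t$ large we have $H=E_t\oplus\Lambda$, so no nonzero element of $\fn$ preserves $E_t$. By a count of dimensions, $\fn$ is a complement of the stabilizer of $E_t$ in $\fg$.

The derivative of $t\mapsto E_t$ is induced by an element of $\fg$, hence by an element of $\fn$. It is also induced by a nonzero multiple of $\Theta(\bq(t))$. Both endomorphisms vanish on $\Lambda$ and take values in $\Lambda$, so they are equal. Thus $\Theta(\bq(t))\in\fg$ whenever $\mathrm{Im}\,t$ is large.

By \eqref{e.qt}, $\Theta(\bq(t))$ is an absolutely convergent series of exponentials $e^{2\pi i\mu t}$, with $\mu$ in a discrete subset of $[0,\infty)$. Each coefficient of this series therefore lies in $\fg$. If $\mu=\sum n_jm_j$ is uniquely represented, the corresponding coefficient is a nonzero multiple of $\Theta_{\bn}$.
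\end{proof}

\subsection{Proof of Theorem \ref{t.crit}}

We may assume that the given direction is horizontal. Let $\mathbf e_1,\dots,\mathbf e_c$ be the standard basis of $\Zset^c$. By hypothesis i), the number $km_1$ is uniquely represented for $0\leq k\leq g-2$. So $\Theta_{k\mathbf e_1}\in\fg$ for these $k$.

\begin{lemma}\label{l.irr}
The representation $V$ of $\fg$ is irreducible.
\end{lemma}

\begin{proof}
Let $T$ be an endomorphism of $V$ which commutes with $\fg$, extended by $0$ on $H^{st}$. By Lemma \ref{l.blocks} it preserves $E_t$, $\overline{E_t}$ and each $\cF_k$. By Lemma \ref{l.limit} it preserves $\Lambda$, so it acts on $\mathcal P=H/\Lambda$. This action describes $T$ on $E_t$ in the frame $\alpha(\bq(t))$, for all $t$. Letting $t\to i\infty$, we see that it preserves the filtration of $\mathcal P$ by degree. It also kills the constants. We study the induced action on $\mathcal Q=\mathcal P/\Cset$, which has the basis $(x-a_1)^l$, $1\leq l\leq g-1$.

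Put $b_l(q)=b_{1,l}(\cdot,q\mathbf e_1)$. For $l\geq1$ these functionals vanish on the constants. For small $q$, the functionals $b_1(q),\dots,b_{g-1}(q)$ form a basis of the dual of $\mathcal Q$. By \eqref{e.Theta},
$$\Xi(q):=\Theta(q\mathbf e_1)-\Theta_0=2m_1\ell_1^2\sum_{l=1}^{g-1}q^l\,b_l(q)\otimes b_l(q)+O(q^g).$$
For $1\leq k\leq g-2$, let $I_k\subset\mathcal Q$ be the set of values $v(0)$ of the holomorphic germs $v(q)\in\mathcal Q$ such that $\Xi(q)v(q)=O(q^{k+1})$. The formula for $\Xi$ shows that $I_k$ is the common kernel of $b_1(0),\dots,b_k(0)$. So $I_k$ is spanned by the $(x-a_1)^l$ with $l>k$.

Since $T$ commutes with $\Xi(q)$ modulo $q^{g-1}$, it preserves each $I_k$. It also preserves the filtration by degree, which is opposite to the filtration by the $I_k$. Hence $T$ is diagonal in the basis $(x-a_1)^l$.

We now use hypothesis ii). If $c=2$, then $T$ preserves
$$\ker\Theta_0=\{A:\ A(a_1)=A(a_2)=0\}.$$
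The image of this space in $\mathcal Q$ is the kernel of the functional $A\mapsto A(a_2)-A(a_1)$. If $m_2$ is uniquely represented, then $T$ commutes with
$$\Theta_{\mathbf e_2}=2m_2\ell_2^2\,b_{2,1}(\cdot,0)\otimes b_{2,1}(\cdot,0),$$
so it preserves the kernel of the functional $A\mapsto A'(a_2)$. In both cases, $T$ preserves the kernel of a functional which is nonzero on every basis vector $(x-a_1)^l$. A diagonal operator with this property is a scalar.

The projection $H\to V$ also preserves $\Lambda$, and it identifies $\mathcal Q$ with $V/(V\cap\Lambda)$, hence with $V\cap E_t$. So $T$ is a scalar on $\cE_V$. By Lemma \ref{l.blocks} ii), it is a scalar on $V$. Since $\fg$ is semisimple, $V$ is irreducible.
\end{proof}

The element $\Theta_{\mathbf e_1}$ of $\fg$ has rank one, and it is nonzero on $V$. Identify $\fsp(V)$ with $\mathrm{Sym}^2V$. The set of lines $[v]$ in $V$ such that $v^2\in\fg_V$ is then nonempty, closed and $G$-invariant. By the Borel fixed point theorem, it contains the highest weight line. So twice the highest weight of $V$ is a root of $\fg_V$.

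Since $V$ is faithful and irreducible, this forces $\fg_V$ to be simple. Among irreducible root systems, only those of type $C_n$, $n\geq1$, have a root divisible by $2$ in the weight lattice. Half of the dominant such root is the highest weight of the standard representation. Therefore $\fg_V=\fsp(V)$, and the spectrum is simple by Theorem \ref{t.EM}. \hfill$\Box$

\subsection{Proof of Corollary \ref{c.two}}

Number the two cylinders so that $m_1/m_2=p/p'$ in lowest terms, with $p'\geq g-1$. If $(g-2)p=n_1p+n_2p'$ with $n_1,n_2\geq0$, then $p'$ divides $g-2-n_1$, which lies between $0$ and $g-2$. So $n_1=g-2$ and $n_2=0$. Thus Theorem \ref{t.crit} applies.

Now let $N\geq2g-1$. Take a horizontal cylinder of height $1$ and circumference $N-1$. Cut its bottom boundary into segments $K_1,\dots,K_{2g-2}$ of positive integer lengths, with $K_1$ of length $1$. Cut its top boundary into segments of the same lengths in the reverse order, with vertices at integer positions. Glue the two copies of $K_j$ for $j\geq2$. Between the two copies of $K_1$, insert a cylinder made of one square.

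The result is a reduced origami with $N$ squares in $\cH^{\hyp}(2g-2)$. The hyperelliptic involution rotates each of the two cylinders by $\pi$. The two horizontal moduli have ratio $N-1\geq g-1$, as required. Finally, an origami in $\cH(2g-2)$ has at least $2g-1$ squares, since its cone angle is $2\pi(2g-1)$. \hfill$\Box$

\end{document}
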